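# Berry–Esseen bounds for the effective resistance of random electric networks without ellipticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the effective resistance of the discrete torus and of the cube of side $n$ in $\mathbb Z^d$, $d\ge2$, with nonconstant i.i.d. conductances in $[0,\infty]$. We assume only that the positive conductances are supercritical and the infinite ones subcritical. We prove a central limit theorem with error $O(n^{-d/2})$ in Kolmogorov distance, and show that this order cannot be improved in general. On the torus the bound holds with the limiting centring and variance. For elliptic conductances, this removes a logarithmic factor from a theorem of Gloria and Nolen.

## 1. Introduction

A disordered conductor can be modelled by giving independent conductances $c_e$, of common law $\mu$, to the edges of $\mathbb Z^d$. The value $0$ represents a broken wire and the value $\infty$ a short circuit. The *effective conductance* of the cube $\{0,\dots,n\}^d$ is
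$$\mathcal C_n=\inf_v\sum_e c_e\,dv(e)^2,$$
where $v=0$ on the face $x_1=0$ and $v=1$ on the face $x_1=n$. The *effective resistance* is $\mathcal R_n=1/\mathcal C_n$, and the *mean conductivity* is $\mathcal A_n=n^{2-d}\mathcal C_n$. We use the same notation on the torus of side $n$.

One expects $\mathcal A_n$ to fluctuate like an average of $n^d$ independent variables. Rossignol [R, Theorem 5.2] confirmed this on the torus when $\mu$ is *elliptic*, that is, carried by a compact subset of $(0,\infty)$. He showed that $\operatorname{Var}\mathcal R_n=\Theta(n^{4-3d})$ and that $\mathcal R_n$ is asymptotically Gaussian. He gave no rate and left the cube open.

Let $p_c$ be the critical probability of bond percolation, let $\Phi$ be the standard Gaussian distribution function, and write $d_K(W)=\sup_t|\mathbb P(W\le t)-\Phi(t)|$. Our only hypothesis is that $\mu$ is not a point mass and
$$\mu((0,\infty])>p_c>\mu(\{\infty\}).\tag{1.1}$$
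If either inequality is strictly reversed, then $\mathcal C_n$ equals $0$ or $\infty$ with probability tending to one. Our main result, Theorem 5.1, provides $a,\sigma\in(0,\infty)$ such that, on the torus,
$$d_K\Big(n^{d/2}\,\frac{\mathcal A_n-a}{\sigma}\Big)\le Cn^{-d/2}.\tag{1.2}$$
The same holds on the cube with $a,\sigma$ replaced by sequences converging to them, and there are corresponding statements for $\mathcal R_n$. Theorem 5.2 shows that the rate is optimal.

Section 3 develops regularity estimates under (1.1). In place of ellipticity we use the fact that, near a typical edge, a bottleneck path and a bottleneck cut of comparable conductance can both be found locally. Section 4 proves a general Berry–Esseen theorem in which second differences enter only through a weighted operator norm. This matters because their absolute values decay like $|j-k|^{-d}$, and summing them costs a logarithm. In Section 5 we apply this theorem, and we control the centring by doubling the torus.

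Let us compare with earlier work. Nolen [N] obtained a normal approximation in a continuum model. Biskup, Salvi and Wolff [BSW] treated cubes with linear boundary data and small ellipticity contrast. The closest result is that of Gloria and Nolen [GN], for elliptic laws on the torus. They obtain the rate $n^{-d/2}\log n$ with the exact mean and variance. They also prove (1.2) with an additional factor $\log^dn$, which they expected to be optimal.

The latter bound uses the estimate $O(n^{-d}\log^dn)$ of [GNO] for the bias. Duerinckx, Gloria and Otto [DGO] bound the error in the rescaled variance by $O(n^{-d/2}\log^{d/2}n)$. We improve these two estimates to $O(n^{-d})$ and $O(n^{-d+\varepsilon})$. A bias of order $n^{-d}$ was established by Clozeau, Josien, Otto and Xu [CJOX] for continuum coefficients of Gaussian type, and our doubling argument is a discrete relative of their interpolation between periodized ensembles.

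Without ellipticity, regularity and corrector estimates are known for laws on $\{0\}\cup[\lambda,1]$ [AD, D], and under moment conditions on $c_e$ and $1/c_e$ [AN, GQ]. We know of no earlier central limit theorem for $\mathcal C_n$ that covers Bernoulli percolation.

Several tools are borrowed. Combining sensitivity estimates with concentration goes back to Naddaf and Spencer and to [GO]; see [GQ] for its use with hole-filling. The regularity iteration follows Avellaneda–Lin and Armstrong–Smart [AS], and coarse-graining along a percolation cluster follows [AD]. Section 4 builds on Chatterjee's form of Stein's method [C1, C2], the second of which uses the operator norm of the Hessian for smooth functions. It also uses the iterated covariance identities of Nourdin and Peccati [NP] and a smoothing argument in the manner of Bolthausen [B].

## 2. Preliminaries

### 2.1. Effective conductance and the random setting

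Let $\mathsf G_n$ be the torus $\mathbb T_n=(\mathbb Z/n\mathbb Z)^d$ or the cube, and put $N=n^d$. The faces $x_1=0$ and $x_1=n$ of the cube are its *electrodes*. Edges $e=(e_-,e_+)$ are oriented positively and located at $e_-$, and $dh(e)=h(e_+)-h(e_-)$. Distances and the balls $B_R(x)$ refer to the sup norm.

Let $\xi$ be the indicator of the edges in the first direction. Let $V$ be the space of gradients of functions on $\mathsf G_n$ that vanish on the electrodes, if there are any. With $0\cdot\infty=0$, set
$$F(c)=\min_{g\in\xi+V}\sum_ec_eg_e^2,\qquad \mathcal C_n=F/n^2,\qquad\mathcal A_n=F/N.$$
From now on $g$ denotes the minimizer. On the torus this agrees with the definition by flows in [R]. Indeed, a sourceless flow $\vartheta$ of unit flux satisfies $\sum\vartheta_eg_e=n$. Its energy is therefore at least $n^2/F$, with equality for $\vartheta=ncg/F$.

Until Section 5.4 we assume that $\mu$ is carried by $(0,\infty)$ and that
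$$\mu[\lambda,\infty)\ge p_0>p_c,\qquad \mu(M,\infty)\le p_1<p_c,\qquad \mu(0,b_0]\wedge\mu[b_1,\infty)\ge p_2>0,\tag{2.1}$$
where $0<\lambda<M$ and $0<b_0<b_1$. *Constants depend on $\mu$ only through these parameters.* The third condition is used only to bound the variance from below. We always take $n$ large.

An event indexed by $R$ holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(R^{-p})$ for every $p$. We shall use the following consequence of [BBLM, Theorem 2]. If $Z$ is a function of independent variables and $\Delta_kZ$ is its increment when the $k$th variable is resampled, then
$$\|Z-\mathbb EZ\|_{L^p}\le C_p\Big\|\Big(\sum_k(\Delta_kZ)^2\Big)^{1/2}\Big\|_{L^p},\qquad p\ge2.\tag{2.2}$$

### 2.2. Changing finitely many conductances

Write $\langle f,f'\rangle=\sum c_ef_ef'_e$. Let $\|\cdot\|$ be the associated norm and $P$ the orthogonal projection on $V$. Unweighted $\ell^p$ norms are written $\|\cdot\|_p$. Edges inside an electrode do not affect $F$ and are omitted from the following definitions. Set
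$$\kappa_j=\min\Big\{\sum_{e\ne j}c_ew_e^2: w\in V,\ w_j=1\Big\},\qquad v_j=\frac{c_j+\kappa_j}{\sqrt{\kappa_j}},\qquad y_j=v_jg_j.$$
Define $\psi_j\in V$ by $\langle\psi_j,w\rangle=v_jw_j$ for all $w\in V$. It equals $\kappa_j^{-1/2}$ times the minimizer defining $\kappa_j$, so its energy off $j$ is $1$. Put $K_{jk}=\langle\psi_j,\psi_k\rangle$ for $j\ne k$, and $K_{jj}=0$. To a new value $c'_j$ associate
$$\tau_j=\frac{\kappa_j}{c_j+\kappa_j}-\frac{\kappa_j}{c_j'+\kappa_j}\in[-1,1].$$
The next lemma is the usual finite-rank perturbation formula (compare [BSW]).

**Lemma 2.1.** *If $c'=c$ outside a set $U$ of edges, then*
$$g'=g-\sum_{j\in U}z_j\psi_j,\qquad F(c')-F(c)=\sum_{j\in U}z_jy_j,\qquad\text{where}\quad z_j=\tau_j\Big(y_j-\sum_{k\in U}K_{jk}z_k\Big).$$

*Proof.* Put $z_j=(c_j'-c_j)g_j'/v_j$. The Euler–Lagrange equations give $\langle g'-g,w\rangle=-\sum z_jv_jw_j$ for $w\in V$, which is the first identity. They also give $F(c')-F(c)=\sum(c'_j-c_j)g_jg_j'$, which is the second. The third is the first evaluated at $j$. ∎

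Let $\Delta_j$ denote the increment when $c_j$ is replaced by $c_j'$. For $U=\{j\}$ we obtain
$$\Delta_jF=\tau_jy_j^2=(c_j'-c_j)g_jg_j',\qquad g'=g-\tau_jy_j\psi_j,\qquad g_j'=\frac{c_j+\kappa_j}{c_j'+\kappa_j}\,g_j.\tag{2.3}$$
In particular $c_j'g_j'^2\le y_j^2$, and for any set $B$ of edges
$$\sum_Bc'g'^2\le2\sum_Bcg^2+3y_j^2.\tag{2.4}$$
For $U=\{j,k\}$, elimination of $z_j,z_k$ gives
$$\Delta_j\Delta_kF=\tau_j\tau_k\big[-2y_jy_kK_{jk}+K_{jk}^2\,(F(c')-F(c))\big].\tag{2.5}$$

### 2.3. Percolation at all levels

In a bond configuration, call a rectangle *$r$-connected* if exactly one of its clusters has diameter at least $r$, and this *large cluster* meets all $2d$ faces. For $r\le n/10$, let $Q(x,r)$ be the ball of radius $4r$ about $x$ in $\mathsf G_n$. It is a rectangle with sides in $[4r,8r]$.

**Definition 2.2.** The rectangle $Q(x,r)$ has *property* (P) if it is $r$-connected in $\{c\ge t\}$ for every $t\in(0,\lambda]$, and contains no path of diameter at least $r$ in $\{c>M\}$. The vertex $x$ is *$r$-regular* if (P) holds and survives every change of two conductances within $[0,\infty)$.

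**Lemma 2.3.** *For some $\beta>0$, $\mathbb P(x\text{ is not $r$-regular})\le Ce^{-r^\beta}$.*

*Proof.* Let $\epsilon_r(p)$ be the largest probability that a rectangle with sides in $[4r,8r]$ is not $r$-connected in percolation with parameter $p$. For fixed $p>p_c$, a cube of side $4r$ is $r$-connected with probability tending to one ([PP]; see also [G, §7.4]). If two $r$-connected rectangles differ in only one coordinate, and overlap there over a length at least $r$, then their large clusters intersect. Covering a rectangle by $3^d$ cubes with overlaps at least $2r$ thus gives $\epsilon_r(p)\to0$.

We need uniformity in $p\ge p_0$. Let $100L\le r\le10^4L$, and cut each side into intervals with lengths in $[2L,4L]$. A *block* is a product of unions of two consecutive intervals; it is *bad* if it is not $L$-connected. A *layer* consists of the blocks with a given index in a given direction.

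Suppose that, in each direction, at most nine layers contain a bad block. Since $d\ge2$, the large clusters of the blocks in all remaining layers join into a single cluster, which meets every face. A path of diameter at least $r$ crosses one of these layers. It then has a subpath of diameter $L$ in one of that layer's blocks, so it belongs to this cluster. Hence the rectangle is $r$-connected.

This applies if no two bad blocks are disjoint, so $\epsilon_r\le C_1\epsilon_L^2$. Each $p\in[p_0,1]$ has a neighbourhood on which $\epsilon_L\le1/(2C_1)$ for some $L$. Iteration and compactness give $\epsilon_r(p)\le Ce^{-r^\beta}$ uniformly. Moreover, if no block is bad, the rectangle stays $r$-connected after any change of three edges. This stronger property thus satisfies a bound of the same form.

In $Q(x,r)$, the configurations $\{c\ge t\}$ with $t\le\lambda$ are those with $t=\lambda$ or $t=c_e<\lambda$ for some edge $e$. Given $c_e$, the latter agrees off $e$ with a percolation of parameter at least $p_0$. A union bound over $e$ treats the first part of (P). The second part follows from the exponential decay of the radius of subcritical clusters [G, Theorem 5.4]: removing two edges from a path of diameter $r$ leaves a piece of diameter at least $r/3-1$. ∎

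Let $\ell(R)$ be the least power of two not smaller than $(\log R)^{2/\beta}$. A *scale* is a power of $16$ in $[R_*,n/30]$, where $R_*$ is a large fixed power of $16$. The largest scale is denoted by $R_0$.

## 3. Regularity of harmonic functions

### 3.1. Local estimates

Write $\mathcal E_B(h)=\sum_{e\subset B}c_e\,dh(e)^2$. A function $h$ is *harmonic* at a vertex if the flow $c\,dh$ satisfies the node law there.

**Lemma 3.1.** *Suppose that $Q=Q(j_-,r)$ has property* (P) *once the edge $j$ is deleted. Let $h$ be constant on the part of $Q$ in an electrode, and harmonic at all other vertices within distance $r$ of $j_-$. Then*
$$v_j|dh(j)|\le Cr^d\,\mathcal E_Q(h)^{1/2}.$$

*Proof.* Let $t$ be the largest number such that $j_-$ and $j_+$ are joined in $Q\setminus j$ by a path in $\{c\ge t\}$, the electrode being regarded as one vertex. Put $t'=Mt/\lambda>t$, and let $S_\pm$ be the clusters of $j_\pm$ in $Q\setminus j$ for $\{c>t'\}$.

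We claim that one of them, say $S$, has diameter less than $r$ and avoids the electrode. By maximality of $t$, they cannot both meet the electrode. If the claim fails, one of them therefore has diameter at least $r$. Then $t'<M$, so $t''=t'\wedge\lambda>t$. The large cluster of $\{c\ge t''\}$ meets every face of $Q$ and contains each of $S_\pm$ that has diameter at least $r$. Hence $j_\pm$ are joined at level $t''$, a contradiction.

The set $S$ contains exactly one endpoint of $j$, and its other boundary edges have conductance at most $t'$. Using the path, and the test function $\mathbf 1_S$, we get $t/(Cr^d)\le\kappa_j\le Cr^dt$. Summing $dh$ along the path, and the node law over $S$, we get
$$dh(j)^2\le Cr^dt^{-1}\mathcal E_Q(h),\qquad (c_jdh(j))^2\le Cr^dt\,\mathcal E_Q(h).$$
Since $v_j=\sqrt{\kappa_j}+c_j/\sqrt{\kappa_j}$, the lemma follows. ∎

Suppose that such a rectangle $Q_j$ is chosen for each $j$. By Riesz representation, there is $\theta_j$ supported in $Q_j$, with $\|\theta_j\|\le Cr^d$, such that $v_jdh(j)=\langle\theta_j,dh\rangle$ for all $h$ as in the lemma. If $f$ is supported on edges with no endpoint in $Q_k$, then $Pf$ is locally the gradient of such a function. Therefore
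$$\langle f,\psi_k\rangle=v_k(Pf)_k=\langle Pf,\theta_k\rangle.\tag{3.1}$$
As $\psi_k$ is the gradient of a function harmonic away from $k$, it follows that
$$K_{jk}=\langle\theta_j,\psi_k\rangle=\langle P\theta_j,\theta_k\rangle\qquad\text{if }Q_j\cap Q_k=\varnothing.\tag{3.2}$$

### 3.2. Unfolding and coarse-graining

Let $\pi:\mathbb Z^d\to\mathsf G_n$ be the quotient map for the torus. For the cube, let it be the folding along the *mirrors* $\{x_i=kn\}$, $k\in\mathbb Z$. Give an edge $e$ of $\mathbb Z^d$ the conductance $2^{m}c_{\pi e}$, where $m<d$ is the number of mirrors containing it. Level sets always refer to $c\circ\pi$, and regularity of $x$ means regularity of $\pi x$.

The minimizer lifts to the gradient of a function $u$ that is harmonic on $\mathbb Z^d$, with $u-x_1$ periodic. For the cube, use odd reflections in the first direction and even reflections in the others.

Let $\hat Q(x,r)$ be the component of $\pi^{-1}Q(\pi x,r)$ containing $x$. It is a rectangle between $B_{4r}(x)$ and $B_{12r}(x)$. Under (P), each large cluster lifts to a connected set, because it meets the mirror faces. This set meets every face of $\hat Q$ and contains every path in $\hat Q$ of the same level with diameter at least $2r$. Let $\mathcal K(x,r)$ be this set at level $\lambda$. When (P) holds in the rectangles concerned, $\mathcal K(x,r)\subset\mathcal K(x,2r)$, and $\mathcal K(x,r)$ meets $\mathcal K(y,r)$ for neighbours $x,y$.

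A *gauge with cap $\ell$* is a function $\rho\le\ell$, whose values are powers of two, such that each $x$ in its domain is $r$-regular for all powers of two $r\in[\rho(x),\ell]$. Let $x^*$ be the lexicographically first vertex of $\mathcal K(x,\rho(x))$. Put $\bar\rho(x)=13\max_{|y-x|\le1}\rho(y)$ and
$$\tilde h(x)=h(x^*),\qquad \mathsf m_h(x)^2=C_0\,\bar\rho(x)^d\,\mathcal E_{B_{\bar\rho(x)}(x)}(h).$$
Finally, let $\nabla_ih(x)=h(x+e_i)-h(x)$ and $J_{h,i}(x)=c_{(x,x+e_i)}\nabla_ih(x)$.

**Lemma 3.2.** *Let $C_0$ be large. If $h$ is harmonic on $B_{\bar\rho(x)}(x)$ and $w$ is arbitrary, then at $x$*
$$|\nabla\tilde w|\le\mathsf m_w,\qquad|J_h|\le\mathsf m_h,\qquad|J_h|\,|w-\tilde w|\le\mathsf m_h\mathsf m_w.$$
*For the constant gauge $\ell$, only property* (P) *with $r=\ell$ is needed.*

*Proof.* The points $x^*$ and $(x+e_i)^*$ are joined in $B_{\bar\rho(x)}(x)$ by a path of level $\lambda$. This gives the first bound.

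Let $t\le M$ be the largest level at which the cluster of $x$ in $\hat Q(x,\rho(x))$ has diameter at least $2\rho(x)$. Then $x$ is joined to $x^*$ at level $t\wedge\lambda\ge t\lambda/M$. Hence $|w-\tilde w|^2\le C\rho^dt^{-1}\mathcal E_{\hat Q}(w)$ at $x$.

Let $S$ be the cluster of $x$ in $\{c>t\}$. Its edge boundary $\partial S$ lies in $\hat Q$ and has conductances at most $Ct$. The current through an edge with both endpoints in $S$ is at most $\sum_{\partial S}|c\,dh|$. To see this, sum the node law over $S\cap\{h\ge h(z)\}$, where $z$ is the endpoint of higher potential. The same bound is trivial for edges of $\partial S$. Thus $|J_h(x)|^2\le C\rho^dt\,\mathcal E_{\hat Q}(h)$, and the last two bounds follow. ∎

Unless stated otherwise, at scale $R$ we use the constant gauge $\ell=\ell(R)$. Then
$$\sum_{x\in D}\mathsf m_h(x)^2\le\ell^C\mathcal E_{D^+}(h),\tag{3.3}$$
where $D^+$ is the $13\ell$-neighbourhood of $D$. Passing to another gauge with cap $\ell$ changes $\tilde h(x)$ by at most $\mathsf m_h(x)$, since both choices of $x^*$ lie in $\mathcal K(x,\ell)$.

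For finitely supported $\zeta$, the form $I_\zeta(h,w)=\sum_{x,i}\zeta(x+e_i)J_{h,i}(x)\nabla_iw(x)$ is symmetric in $h,w$. If $h$ is harmonic near the support of $\zeta$, testing its equation with $\zeta(w-b)$, for any constant $b$, gives
$$I_\zeta(h,w)=-\sum(w-b)J_h\cdot\nabla\zeta=-\sum(\tilde w-b)J_h\cdot\nabla\zeta+O\Big(\sum|\nabla\zeta|\,\mathsf m_h\mathsf m_w\Big).\tag{3.4}$$

### 3.3. Energy estimates

Call $(x,R)$ *solid* if every vertex of $B_{4R}(x)$ is $\ell(R)$-regular and the least gauge with cap $\ell(R)$ satisfies $\sum_{B_{4R}(x)}\rho^{4d^2}\le C_2R^d$.

For $C_2$ large, this holds w.o.p. Indeed, set $\rho=\ell$ where the least gauge is undefined. The moments of $\rho$ are bounded by Lemma 2.3. Also $\rho\le\ell$, and its range of dependence in $\mathsf G_n$ is $8\ell$. Split the sum into $\ell^C$ sums of independent terms and apply Hoeffding's inequality.

For balls about a given centre, put
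$$\mathsf e_R(h)^2=R^{-d}\mathcal E_{B_{4R}}(h),\qquad [f]_R^2=R^{-d}\sum_{B_R}f^2.$$

**Lemma 3.3.** (i) *If $(x,R)$ is solid and $h$ is harmonic on $B_{4R}(x)$, then*
$$\mathcal E_{B_R}(h)\le(1-1/C)\,\mathcal E_{B_{4R}}(h),\qquad\inf_b\,[\tilde h-b]_R\le CR\,\mathsf e_R(h).$$
(ii) *If all the pairs $(x,R_0)$ are solid, then $F\le CN$ and $\sum_eg_e^2\mathbf 1_{c_e\ge\lambda}\ge N/C$. Moreover $F\le N^2$ after any change of two conductances.*

*Proof.* We use the least gauge. Let $q=2d/(d-1)$ and $q'=2d/(d+1)$. We have
$$\mathbf 1_{|x-e|\le\bar\rho(x)}\le C\bar\rho(x)^{d+1}(1+|x-e|)^{-d-1}.\tag{3.5}$$
The inequalities of Hölder and Young therefore give, for $D\subset B_{3R}$,
$$\|\mathsf m_h\|_{\ell^{q'}(D)}\le C\|\bar\rho^{3d/2+1}\|_{\ell^{2d}(D)}\,\mathcal E_{D^+}(h)^{1/2}\le CR^{1/2}\mathcal E_{D^+}(h)^{1/2}.$$
For $D=B_R$ or $D=B_{3R}\setminus B_{2R}$, the Sobolev–Poincaré inequality bounds $\inf_b\|\tilde h-b\|_{\ell^q(D)}$ by the same quantity. The first choice, with Hölder's inequality and a change of gauge, gives the second assertion of (i).

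With the second choice, apply (3.4) to $w=h$ and a cutoff $\zeta$ whose gradient is $O(1/R)$ and supported in $D$. This gives $\mathcal E_{B_R}\le C(\mathcal E_{B_{4R}}-\mathcal E_{B_R})$, the first assertion.

For (ii), choose a vertex $z_S$ in each cluster $S$ of $\{c>M\}$, on an electrode when possible. Set $\phi(x)=(z_S-x)_1$ for $x\in S$. Then $|\phi|\le\rho$, and $\xi+d\phi\in\xi+V$ vanishes on $\{c>M\}$. Hence $F\le C\sum\rho^2\le CN$. After two changes, the same construction gives $F\le C\ell^2N$.

Finally, $\tilde u-x_1$ is periodic, so $\nabla_1\tilde u$ has mean $1$. Each $\nabla_1\tilde u(x)$ is a sum of increments of $u$ along a path of level $\lambda$. By (3.5), $N\le CN^{1/2}(\sum g_e^2\mathbf 1_{c_e\ge\lambda})^{1/2}$. ∎

### 3.4. Harmonic approximation

On $\mathbb T_n$, let $u_i$ be the analogue of $u$ in direction $i$. The next lemma uses the gauge $\ell(R_0)$, and its sums run over a period.

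**Lemma 3.4.** *There are $\delta_1>0$ and deterministic numbers $\bar a_n\in[1/C,C]$ such that, w.o.p., for all $i$ and all periodic vector fields $f$,*
$$\inf_b\|\tilde u_i-x_i-b\|_2\le n^{d/2+1-\delta_1},\qquad\Big|\sum f\cdot(J_{u_i}-\bar a_ne_i)\Big|\le n^{d/2-\delta_1}\big(\|f\|_2+n\|\nabla f\|_2\big).$$

*Proof.* W.o.p., all pairs $(x,R)$ with $R\ge\sqrt n$ are solid. On this event, iteration of Lemma 3.3 gives $\mathcal E_{B_{\sqrt n}(x)}(u_i)\le Cn^{d-\alpha}$ for some $\alpha\in(0,1)$. Take $Q_k=Q(k_-,\ell)$. By Lemma 3.1, the number $\Gamma=\ell^Cn^{(d-\alpha)/2}$ bounds every $|y_k|$. It also bounds $\mathsf m_{u_i}$, even after one conductance is changed, by (2.4).

Let $\Lambda_x(h)$ be a fixed component of $J_h(x)$ or of $\nabla\tilde h(x)$, with $x^*=x$ where (P) fails. By Lemma 3.2, on locally harmonic functions $\Lambda_x(h)=\langle\vartheta_x,dh\rangle$, where $\vartheta_x$ is supported in $B_{13\ell}(x)$ and $\|\vartheta_x\|\le\ell^C$. If $|x-k|>20\ell$, the functional $\Lambda_x$ does not depend on $c_k$. By (2.3) and (3.1),
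$$\Delta_k\big(\Lambda_x(u_i)\big)=-\tau_ky_k\langle P\vartheta_x,\theta_k\rangle.$$
For the other $x$, both sides are bounded by $\ell^C\Gamma$. The supports of the $\vartheta_x$, and those of the $\theta_k$, overlap at most $\ell^C$ times. Since $P$ is a contraction, $\Psi=\sum_xf_x\Lambda_x(u_i)$ satisfies
$$\sum_k(\Delta_k\Psi)^2\le\ell^Cn^{d-\alpha}\|f\|_2^2.$$

Take for $f$ a translate of the uniform probability $\chi$ on $B_s$, where $s=n^{1-\alpha/(2d)}$. The right side is then at most $\ell^Cn^{-\alpha/2}$. Apply (2.2) to $\Psi$ truncated at $\pm N$, and use translation invariance. W.o.p., all the values of $\chi*\Lambda(u_i)$ lie within $n^{-\alpha/6}$ of one deterministic number. So does their spatial mean.

The spatial mean of $\nabla\tilde u_i$ is $e_i$. That of $J_{u_i,i}$ has the law of $F/N$, which lies in $[1/C,C]$ w.o.p. That of $J_{u_i,i'}$, for $i'\ne i$, has a symmetric law, by reflection. Hence, w.o.p.,
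$$|\chi*\nabla\tilde u_i-e_i|+|\chi*J_{u_i}-\bar a_ne_i|\le Cn^{-\alpha/6}\quad\text{everywhere}.$$
Now use $\|f-\chi*f\|_2\le Cs\|\nabla f\|_2$ and $\|\nabla\tilde u_i\|_2+\|J_{u_i}\|_2\le\ell^Cn^{d/2}$. The lemma follows with $\delta_1=\alpha/(4d)$. ∎

Put $\delta=\delta_1/(50d)$. Let $\mathsf L$ be the ordinary lattice Laplacian. Let $\varphi_R$ be an even probability kernel supported in $B_s$, where $s=R^{1-2\delta}$, with $|\nabla^3\varphi_R|\le Cs^{-d-3}$. Call $(x,R)$ *good* if it is solid and every $h$ harmonic on $B_{4R}(x)$ satisfies
$$|\mathsf L(\varphi_R*\tilde h)|\le R^{-1-\delta}\,\mathsf e_R(h)\quad\text{on }B_R(x).\tag{3.6}$$
This event depends only on the conductances within distance $5R$ of $\pi x$.

**Lemma 3.5.** *The pair $(x,R)$ is good w.o.p. in $R$, uniformly in $x$ and $n$.*

*Proof.* The mirrors cut $B_{4R}(x)$ into at most $2^d$ open chambers, in each of which the conductances are i.i.d. Complete each chamber to a torus of side $30R$ by independent conductances. W.o.p., $(x,R)$ is solid and the conclusions of Lemmas 3.3(ii) and 3.4 hold on all these tori. Write $\bar a=\bar a_{30R}$.

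Normalize $h$ so that $\mathsf e_R(h)\le1$ and $\tilde h$ has mean zero on $B_{3R}$. On that ball, $\|\mathsf m_h\|_2+R^{-1}\|\tilde h\|_2\le\ell^CR^{d/2}$.

Let $t=R^{1-\delta_1/4}$. Let $\zeta$ be supported in $B_{2R+2}$, in one chamber and at distance at least $t/2$ from the mirrors, with $|\nabla\zeta|\le C/t$ and $|\nabla^2\zeta|\le C/t^2$. By (3.4) and the first estimate of Lemma 3.4,
$$I_\zeta(h,u_i)=-\sum x_iJ_h\cdot\nabla\zeta+O(E)=\sum_z\zeta(z+e_i)J_{h,i}(z)+O(E),$$
where $E=\ell^CR^{d-\delta_1}(R/t)^2$. By (3.4) and the second estimate, with $f=\tilde h\nabla\zeta$,
$$I_\zeta(u_i,h)=-\bar a\sum\tilde h\nabla_i\zeta+O(E)=\bar a\sum_z\zeta(z+e_i)\nabla_i\tilde h(z)+O(E).$$
The two left sides are equal.

Now let $\eta$ be supported in $B_{2R}$, with $|\nabla^3\eta|\le R^{-2}$. Let $\chi$ be a smooth cutoff that vanishes within distance $t$ of the mirrors and equals $1$ beyond distance $2t$. Apply the above in each chamber with $\zeta(z+e_i)=\chi(z)\nabla_i\eta(z)$. By Cauchy–Schwarz, the strips where $\chi\ne1$ contribute at most $\ell^CR^d(t/R)^{1/2}$. Thus
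$$\Big|\sum(J_h-\bar a\nabla\tilde h)\cdot\nabla\eta\Big|\le\ell^CR^{d-\delta_1/8}.$$
But $\sum J_h\cdot\nabla\eta=0$. Taking for $\eta$ a multiple of a translate of $\varphi_R$ gives
$$|\mathsf L(\varphi_R*\tilde h)|\le\ell^CR^{-1-\delta_1/8+2(d+3)\delta},$$
which implies (3.6). ∎

**Proposition 3.6.** *Let $r\le R$ be scales, and suppose that $(x,R')$ is good for all scales $R'\in[r,R]$. If $h$ is harmonic on $B_{4R}(x)$, then*
$$\mathsf e_r(h)\le Cr^{\delta/2}\Big(R^{-\delta/2}\mathsf e_R(h)+R^{-1}\inf_b\,[\tilde h-b]_R\Big)\le Cr^{\delta/2}\,\mathsf e_R(h).$$

*Proof.* At a scale $T\in[r,R]$, let $w_T$ solve $\mathsf Lw_T=0$ inside $B_T$, with boundary values $\varphi_T*\tilde h$. By (3.3), (3.6) and the maximum principle,
$$[\tilde h-w_T]_T\le CT^{1-\delta}\mathsf e_T.$$
Put $G_T=\max_{B_{T/2}}|\nabla w_T|$ and $T'=T/16$, and suppose $T'\ge r$. Since $\ell(T)/\ell(T')\in\{1,2\}$, the change of gauge costs at most $\ell^C\mathsf e_T$. Hence $[w_T-w_{T'}]_{T'}\le CT^{1-\delta}\mathsf e_T$. The interior gradient estimate for $\mathsf L$ gives
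$$G_{T'}\le G_T+CT^{-\delta}\mathsf e_T.$$
Formula (3.4), with $w=h$, $b=w_T(x)$ and a cutoff between $B_{T/4}$ and $B_{T/3}$, gives
$$\mathsf e_{T'}^2\le\ell^C\,\mathsf e_T\,(G_T+T^{-\delta}\mathsf e_T).$$
So $m_T=\max(G_T,T^{-\delta/2}\mathsf e_T)$ satisfies $m_{T'}\le(1+CT^{-\delta/2})m_T$, provided $R_*$ is large. The product of these factors is bounded, whence $m_r\le Cm_R$. Bounding $G_R$ by the interior gradient estimate gives the first inequality. The second follows from Lemma 3.3(i). ∎

## 4. A general Berry–Esseen theorem

In this section $\omega=(\omega_j)$ is any finite family of independent variables, and $N\ge1$. For a configuration $\eta$, let $\Delta_j^\eta f$ be the increment of $f$ when its $j$th argument is replaced by $\eta_j$.

**Definition 4.1.** A bounded function $f$ is *controlled* by bounded weights $H_j(\omega)\ge1$ if, for all configurations $\omega,\eta,\zeta$ and all real vectors $a,b$,
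$$|\Delta_j^\eta f(\omega)|\le H_j(\omega),\qquad\Big|\sum_{j\ne k}a_jb_k\,\Delta_j^\eta\Delta_k^\zeta f(\omega)\Big|\le\|aH(\omega)\|_2\,\|bH(\omega)\|_2.$$
Here products of vectors are taken coordinatewise.

Let $\omega^t$ be obtained from $\omega$ by keeping each coordinate with probability $t$ and resampling it otherwise. The Markov operator $\mathcal Mf(\omega)=\int_0^1\mathbb E[f(\omega^t)\mid\omega]\,dt$ preserves the law of $\omega$. Put
$$W=\frac{f-\mathbb Ef}{\sqrt N},\qquad S=\frac1N\sum_jH_j^{10},\qquad S^*=\frac{S+\mathcal MS+\mathcal M^2S}3.$$

**Lemma 4.2.** *Let $f$ be controlled by $H$. Suppose that $\phi\in C^1(\mathbb R)$ satisfies $|\phi'(w+s)-\phi'(w)|\le N^{-1/2}u^3m(w)$ whenever $u\ge1$ and $|s|\le uN^{-1/2}$. Then, with a universal constant $C$,*
$$\big|\mathbb E[W\phi(W)]-\operatorname{Var}(W)\,\mathbb E\phi'(W)\big|\le CN^{-1/2}\,\mathbb E[S^*m(W)].$$

*Proof.* Let $f=\sum_If_I$ be the Walsh (Efron–Stein) decomposition, and put
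$$\mathcal If=\sum_{I\ne\varnothing}\frac{f_I}{|I|}=\int_0^1\big(\mathbb E[f(\omega^t)\mid\omega]-\mathbb Ef\big)\frac{dt}t.$$
If $\eta$ is an independent copy of $\omega$, orthogonality gives
$$\operatorname{Cov}(f_1,f_2)=\tfrac12\sum_j\mathbb E\big[\Delta_j^\eta f_1\,\Delta^\eta_j\mathcal If_2\big].\tag{4.1}$$
Conditioning on whether the coordinates $j,k$ are kept, we find, for fixed $\omega,\eta,\zeta$,
$$\begin{aligned}\Delta_j^\eta\mathcal If(\omega)&=\int_0^1\mathbb E\big[(\Delta_j^\eta-\Delta_j^\omega)f(\omega^t)\big]dt,\\ \Delta_j^\eta\Delta_k^\zeta\mathcal If(\omega)&=\int_0^1t\,\mathbb E\big[(\Delta_j^\eta-\Delta_j^\omega)(\Delta_k^\zeta-\Delta_k^\omega)f(\omega^t)\big]dt.\end{aligned}\tag{4.2}$$
Hence $f$ and $\mathcal If$ are both controlled by $\bar H_j=\max(H_j,2(\mathcal MH_j^2)^{1/2})$. The corresponding sum satisfies $\bar S\le S+2^{10}\mathcal MS$.

Let $T(\omega)=\frac1{2N}\sum_j\mathbb E_\eta[\Delta_j^\eta f\,\Delta_j^\eta\mathcal If]$, so that $\mathbb ET=\operatorname{Var}W$. By (4.1) and the mean value theorem,
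$$\big|\mathbb E[W\phi(W)]-\mathbb E[T\phi'(W)]\big|\le N^{-1/2}\,\mathbb E[\bar Sm(W)].$$
It remains to bound $\operatorname{Cov}(\phi'(W),T)$. We claim that
$$\sum_k|b_k|\,|\Delta_k^\zeta T|\le\frac4N\|\bar H^2\|_2\,\|b\bar H^2\|_2.\tag{4.3}$$
By choosing the signs of $b$, it suffices to bound $\sum b_k\Delta_k^\zeta T$. Let $D,D'$ be the matrices of second differences of $f$ and $\mathcal If$, with zero diagonal. For $j\ne k$,
$$\Delta_k^\zeta\big(\Delta_j^\eta f\,\Delta_j^\eta\mathcal If\big)=D_{jk}\,\Delta_j^\eta\mathcal If+D'_{jk}\,\Delta_j^\eta f+D_{jk}D'_{jk}.$$
Multiply by $b_k$ and sum over $j,k$. Each of the first two terms contributes at most $\|\bar H^2\|_2\|b\bar H\|_2$. The matrices $(D_{jk}/\bar H_j\bar H_k)$ and $(D'_{jk}/\bar H_j\bar H_k)$ are contractions, so their entrywise product has absolute row and column sums at most $1$. By Schur's test, the third term contributes at most $\|\bar H^2\|_2\|b\bar H^2\|_2$. For $j=k$, the increment is at most $5\bar H_k^2$. This proves (4.3).

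Apply (4.1) a second time:
$$|\operatorname{Cov}(\phi'(W),T)|\le N^{-1/2}\,\mathbb E\Big[m(W)\sum_kH_k^3\,|\Delta_k^\eta\mathcal IT|\Big].$$
Use (4.2) for $T$, and then (4.3) at $\omega^t$ with $b_k=H_k(\omega)^3$. Since $x^6y^4\le x^{10}+y^{10}$, the inner sum is at most $8(S+\mathcal M\bar S)\le CS^*$. ∎

**Theorem 4.3.** *Let $f$ be controlled by $H$. If $\operatorname{Var}f\ge N/A$ and $\|(S-A)_+\|_{L^2}\le AN^{-1/2}$, then*
$$d_K\Big(\frac{f-\mathbb Ef}{\sqrt{\operatorname{Var}f}}\Big)\le C(A)\,N^{-1/2}.$$

*Proof.* After rescaling $f$ and $H$, and changing $A$, we may assume that $\operatorname{Var}W=1$. Let $D=d_K(W)$, let $Z$ be standard Gaussian, and let $\epsilon\ge N^{-1/2}$. Let $h$ equal $1$ on $(-\infty,z]$ and $0$ on $[z+\epsilon,\infty)$, and be affine in between.

The bounded solution of Stein's equation $\phi'(w)-w\phi(w)=h(w)-\mathbb Eh(Z)$ satisfies $|\phi|,|\phi'|\le2$ [CGS, Lemma 2.4]. By the equation,
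$$|\phi'(w+s)-\phi'(w)|\le|s|\big(2+2|w|+\epsilon^{-1}\mathbf 1_{|w-z|\le\epsilon+|s|}\big).$$
So Lemma 4.2 applies with
$$m(w)=2+2|w|+\frac{5}{\epsilon\,(1+(w-z)^2/\epsilon^2)}.$$
The last term has bounded integral and total variation $10/\epsilon$. Hence $\mathbb Em(W)\le C(1+D/\epsilon)$. Also $\mathbb E[(S^*-A)_+m(W)]\le CN^{-1/2}(1+1/\epsilon)\le C$, by the inequalities of Jensen and Cauchy–Schwarz. Taking the supremum over $z$, we obtain
$$D\le\epsilon+C_3N^{-1/2}(1+D/\epsilon),$$
where we may take $C_3\ge1$. Choose $\epsilon=2C_3N^{-1/2}$. ∎

## 5. CLT for the effective resistance of the torus and of the cube

We can now state the main result.

**Theorem 5.1.** *Let $d\ge2$, and let $\mu$ be a law on $[0,\infty]$ that is not a point mass and satisfies* (1.1). *There are $a,\sigma\in(0,\infty)$, common to the torus and the cube, and in each geometry sequences $a_n\to a$ and $\sigma_n\to\sigma$, such that the following holds for large $n$.*

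(i) *With a constant $C=C(d,\mu)$,*
$$d_K\Big(n^{d/2}\,\frac{\mathcal A_n-a_n}{\sigma_n}\Big)+d_K\Big(n^{d/2}\,\frac{n^{d-2}\mathcal R_n-1/a_n}{\sigma_n/a_n^2}\Big)\le Cn^{-d/2}.$$

(ii) *On the torus, $|a_n-a|\le Cn^{-d}$ and $|\sigma_n-\sigma|\le C_\varepsilon n^{-d+\varepsilon}$ for every $\varepsilon>0$. Consequently* (i) *holds there with $a,\sigma$ in place of $a_n,\sigma_n$.*

(iii) *If $\mathbb E[c_e^{-s}]<\infty$ for some $s>0$, then*
$$\operatorname{Var}\mathcal R_n\sim\frac{\sigma^2}{a^4}\,n^{4-3d},\qquad d_K\Big(\frac{\mathcal R_n-\mathbb E\mathcal R_n}{\sqrt{\operatorname{Var}\mathcal R_n}}\Big)\le Cn^{-d/2}.$$
*If $\mathbb E[c_e^s]<\infty$ for some $s>0$, one may take $a_n=\mathbb E\mathcal A_n$ and $\sigma_n^2=n^d\operatorname{Var}\mathcal A_n$.*

**Theorem 5.2.** *Let $c_e=1+\varepsilon B_e$, where the $B_e$ are independent Bernoulli variables of parameter $1/3$ and $\varepsilon=\varepsilon(d)>0$ is small. In both geometries, for large $n$,*
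$$\inf_{m\in\mathbb R,\ s>0}d_K\Big(\frac{\mathcal C_n-m}s\Big)\ge\frac{n^{-d/2}}{C}.$$

In Sections 5.1–5.3 we keep the assumptions of Section 2.1. We set
$$\hat F=F\wedge N^2,\qquad a_n=\mathbb E\hat F/N,\qquad\sigma_n^2=\operatorname{Var}\hat F/N.$$

### 5.1. Normal approximation

Let $\Omega_n$ be the event that all pairs $(x,R_0)$ are good. For an edge $j$, let
$$X_j=\max\big(\{R_*\}\cup\{16R:\ R\text{ is a scale and }(j_-,R)\text{ is not good}\}\big).$$
By Lemma 3.5, $\Omega_n$ holds w.o.p. and $\mathbb EX_j^p\le C_p$ for all $p$. On $\Omega_n$, take $Q_j=Q(j_-,\ell(X_j))$. Since $\mathsf e_{R_0}(u)\le C$, Proposition 3.6 and Lemma 3.1 give
$$\|\theta_j\|+|y_j|+\mathcal E_{Q_j}(u)\le X_j^C.\tag{5.1}$$
Lemma 3.1 still applies after $c_k$ is changed. By (2.3) and (2.4), if $c'=c$ off $\{j,k\}$, then
$$|F(c')-F(c)|\le(X_jX_k)^C.\tag{5.2}$$

**Proposition 5.3.** *The function $\hat F$ is controlled by weights with $\mathbb EH_j^p\le C_p$ for all $p$. Moreover $a_n,\sigma_n\in[1/C,C]$, and*
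$$d_K\Big(\frac{\hat F-Na_n}{\sigma_n\sqrt N}\Big)\le CN^{-1/2}.$$

*Proof.* On $\Omega_n$, the first and second differences of $\hat F$ are those of $F$, by Lemma 3.3(ii). Call a matrix $(m_{jk})$ *tame* if $((X_jX_k)^{-C}m_{jk})$ has operator norm at most $C$, for some constant $C$.

Call $j,k$ *near* if $Q_j\cap Q_k\ne\varnothing$; then $1+|j-k|\le CX_jX_k$. A matrix supported on near pairs, with entries bounded by $(X_jX_k)^C$, is therefore tame, by comparison with the summable kernel $(1+|j-k|)^{-d-1}$. In particular, the Gram matrix $(\langle\theta_j,\theta_k\rangle)$ is tame.

The matrix $\Pi_{jk}=\langle P\theta_j,\theta_k\rangle$ lies between $0$ and this Gram matrix in the sense of quadratic forms, so it is tame too. By Schur's test, so is any matrix with entries bounded by $(X_jX_k)^C\Pi_{jk}^2$. By (2.5), (3.2), (5.1) and (5.2), the matrix $(\Delta_j\Delta_kF)_{j\ne k}$ is the sum of $(-2\tau_jy_j\Pi_{jk}\tau_ky_k)$ and of matrices of the two preceding kinds. It is therefore tame, uniformly in the new values.

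We may thus take $H_j=X_j^C$ on $\Omega_n$, and $H_j=N^3$ elsewhere. The moment bounds follow.

To estimate $S$, let $Y_R$ be the number of edges $j$ for which $(j_-,R)$ is not good. On $\Omega_n$ we have $S\le C+N^{-1}\sum_RR^CY_R$. By Lemma 3.5 and the finite range of dependence, both $\mathbb EY_R$ and $\operatorname{Var}Y_R$ are at most $C_pNR^{-p}$, for all $p$. Hence $\|(S-C)_+\|_{L^2}\le CN^{-1/2}$.

The bounds on $a_n$ come from Lemma 3.3(ii), and the upper bound on $\sigma_n$ from (2.2). For the lower bound, let $D_j\ge0$ be the increment of $\hat F$ when the conductance of $j$ goes from $b_0$ to $b_1$. On $\Omega_n$, (2.3) gives
$$D_j=(b_1-b_0)\,g_j^2\,\frac{(c_j+\kappa_j)^2}{(b_0+\kappa_j)(b_1+\kappa_j)}\ge C^{-1}g_j^2\mathbf 1_{c_j\ge\lambda}.$$
By orthogonality, monotonicity, Cauchy–Schwarz and Lemma 3.3(ii),
$$\operatorname{Var}\hat F\ge\sum_j\operatorname{Var}\mathbb E[\hat F\mid c_j]\ge p_2^2\sum_j(\mathbb ED_j)^2\ge N/C.$$
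Theorem 4.3 now applies. ∎

### 5.2. Convergence of the mean and of the variance

In terms of the Walsh decomposition,
$$\operatorname{Var}\hat F=\sum_jq_j,\qquad q_j=\sum_{I\ni j}\frac{\|\hat F_I\|_{L^2}^2}{|I|}.$$
The quantity $\sqrt{q_j}$ is a seminorm of $\hat F$. It is bounded by $\|\Delta_j\hat F\|_{L^2}\le C$, and it is unaffected by adding dummy variables.

**Lemma 5.4.** *There is $\gamma>0$ such that, for $n\le m\le2n$, the pair $(a_n,\sigma_n^2)$ of $\mathsf G_n$ and the pair $(a_m,\sigma_m^2)$ of $\mathbb T_m$ differ by at most $Cn^{-\gamma}$.*

*Proof.* On $\Omega_n$, the function $\varphi_{R_0}*\tilde u-x_1$ is periodic and its Laplacian is $O(n^{-1-\delta})$. The spectral gap of the periodic Laplacian has order $n^{-2}$. So this function, and hence $\tilde u-x_1$, is within $Cn^{1-\delta}$ of a constant in root mean square.

Fix a small $\varepsilon>0$, and take scales $R\asymp n^{1-\varepsilon}$ and $r\asymp n^\varepsilon$. Let $j$ be an edge at distance more than $6R$ from the boundary, if there is one. Couple the two networks so that they agree on $B_{5R}(j_-)$, and mark the objects of $\mathbb T_m$ with a circle. W.o.p., all pairs with scale at least $r$ are good in both networks.

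The function $h=u-u^\circ$ is harmonic on $B_{4R}(j_-)$. Changing the gauges to $\ell(R)$ costs only a power of $\log n$ in root mean square. Thus
$$\mathsf e_R(h)\le n^{C\varepsilon},\qquad R^{-1}\inf_b\,[\tilde h-b]_R\le n^{C\varepsilon-\delta}.$$
Proposition 3.6 and Lemma 3.1, applied in $\mathsf G_n$, give
$$v_j|g_j-g_j^\circ|\le n^{C\varepsilon-\delta/2},\qquad v_j|g_j|\le n^{C\varepsilon}.$$
The same holds w.o.p. after $c_j$ is resampled. Note that $c_j\le v_j^2$ and $|c_j'-c_j|\le v_jv_j'$. For $\varepsilon$ small, (2.3) therefore shows that, w.o.p.,
$$|c_jg_j^2-c_j(g_j^\circ)^2|+|\Delta_jF-\Delta_jF^\circ|\le n^{-\delta/4}.$$
Hence $q_j$ and $\mathbb E[c_jg_j^2\mathbf 1_{\Omega_n}]$ are within $Cn^{-\delta/4}$ of their analogues on $\mathbb T_m$, which depend only on the direction of $j$.

Both quantities are bounded for every $j$, and the excluded edges form a fraction $O(n^{-\varepsilon})$. Since $\mathbb E\hat F=\sum_j\mathbb E[c_jg_j^2\mathbf 1_{\Omega_n}]+O(1)$, averaging over $j$ proves the lemma. ∎

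### 5.3. Doubling the torus

**Lemma 5.5.** *On the torus, $|a_{2n}-a_n|\le Cn^{-d}$ and $|\sigma_{2n}^2-\sigma_n^2|\le C_\varepsilon n^{-d+\varepsilon}$.*

*Proof.* We work on $\mathbb T_{2n}$, whose edges fall into classes of $2^d$ elements congruent modulo $n$. Call a random configuration *admissible* if each conductance has law $\mu$ and distinct classes are independent. Such a configuration is i.i.d. in every ball of radius $5R_0$. The moment bounds on $X_j$ and the bound on $\mathbb P(\Omega_{2n}^c)$ are union bounds over events in such balls, so they remain valid.

*Step 1: second differences.* Put $w_{jk}=(1+|j-k|)^{-d}$. We claim that, on $\Omega_{2n}$,
$$|\Pi_{jk}|+|\Delta_j\Delta_kF|\le(X_jX_k)^Cw_{jk}\qquad(j\ne k).\tag{5.3}$$
By (5.1) and (5.2), we may assume that $|j-k|\ge10\max(X_j,X_k)$. Let $R$ be the largest scale not exceeding $|j-k|/10$. If $f$ is supported in $B_{4R}(j_-)$, then $Pf$ is the gradient of a function harmonic on $B_{4R}(k_-)$. Proposition 3.6 gives
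$$|\langle f,P\theta_k\rangle|=|\langle Pf,\theta_k\rangle|\le X_k^CR^{-d/2}\|f\|.$$
So the energy of $P\theta_k$ in $B_{4R}(j_-)$ is at most $X_k^CR^{-d}$. A second application of the proposition, at $j_-$, bounds $\Pi_{jk}$. Then (2.5) gives (5.3).

*Step 2: third differences.* Let $j,k,l$ be distinct, with $k,l$ congruent, and suppose that the eight configurations involved are admissible. We claim that, w.o.p.,
$$|\Delta_j\Delta_k\Delta_lF|\le n^{C\varepsilon-d}(w_{jk}+w_{jl}).\tag{5.4}$$
We may assume that $|j-l|\ge n/2$ and that every $X_e$ is at most $n^\varepsilon$. Let $C'$ be large. If $|j-k|\le n^{C'\varepsilon}$, apply (5.3) to $j,l$ before and after changing $c_k$.

Otherwise, $K_{jk},K_{jl},K_{kl}$ are at most $1/8$ in absolute value, by (3.2) and (5.3). For $U\subset\{j,k,l\}$, Lemma 2.1 then gives the convergent expansion
$$F(c')-F(c)=\sum_{m\ge0}(-1)^my^{\mathsf T}\tau(K\tau)^my,$$
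a sum over walks in $U$. The third difference retains only the walks that visit all three edges. Each of these uses two different entries among $K_{jk},K_{jl},K_{kl}$. This proves (5.4).

*Step 3: interpolation.* Let $\Theta$ be a bounded function of the edge variables. We pass from the i.i.d. law to the $n$-periodic law one edge at a time. Suppose that, in some class, the edges $k_1,\dots,k_i$ carry a common value $Z$ and the edge $l$ carries an independent value $Z'$. By exchangeability, giving $l$ the value $Z$ changes $\mathbb E\Theta$ by
$$\tfrac12\,\mathbb E\big[\Theta(Z;Z)-\Theta(Z;Z')-\Theta(Z';Z)+\Theta(Z';Z')\big].$$
Changing $k_1,\dots,k_i$ successively writes this as a sum of $i$ mixed differences. The total change is thus a sum of $O(n^d)$ terms $\pm\frac12\mathbb E\Delta_k\Delta_l\Theta$, one for each pair of congruent edges. All the configurations involved are admissible.

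*Step 4: the mean.* Take $\Theta=\hat F$. Congruent edges are at distance $n$, so each term is $O(n^{-d})$ by (5.3). For periodic $c$ we have $F_{\mathbb T_{2n}}=2^dF_{\mathbb T_n}$, and both truncations are inactive w.o.p. Hence $(2n)^d|a_{2n}-a_n|\le C$.

*Step 5: the variance.* Let $b,b'$ be independent with law $\mu$, and put $Y(c)=\hat F(c^{j\leftarrow b})-\hat F(c^{j\leftarrow b'})$. The Walsh decomposition gives
$$q_j=\tfrac12\int_0^1\mathbb E[Y(c)Y(c^t)]\,dt.$$
Apply Step 3 to $\Theta=Y(c)Y(c^t)$, with the pairs $(c_e,c_e^t)$ as edge variables. Terms with $j\in\{k,l\}$ vanish. By the product rule, (5.1), (5.3) and (5.4), each other term is at most $n^{C\varepsilon-d}(w_{jk}+w_{jl})$. Their sum is $O(n^{C\varepsilon-d}\log n)$.

It remains to identify the periodic expression. Let $c$ be periodic, and give all $2^d$ copies of $j$ the value $b$. This changes $F_{\mathbb T_{2n}}$ by exactly $2^d\Delta_jF_{\mathbb T_n}$. By telescoping and symmetry, the change also equals $2^d\Delta_jF_{\mathbb T_{2n}}$, plus a bounded number of second differences at congruent edges. By (5.3), $Y(c)$ is therefore within $n^{C\varepsilon-d}$ of its analogue on $\mathbb T_n$, w.o.p. The same holds for $Y(c^t)$.

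So the values of $q_j$ on the two tori differ by $O(n^{C\varepsilon-d})$. Sum over the $d$ directions and rename $\varepsilon$. ∎

### 5.4. Proof of Theorem 5.1

Let $\mu$ be as in the theorem, and put $c^{(k)}=(c\vee k^{-1})\wedge k$. For large $k$, the laws of $c^{(k)}$ satisfy (2.1) with parameters independent of $k$.

For fixed $n$, $F(c^{(k)})\to F(c)$ in $[0,\infty]$. The upper bound follows by testing with a minimizer for $c$. For the lower bound, take a subsequence along which the energies are bounded. The minimizers are then bounded on $\{c>0\}$, and the restrictions of $\xi+V$ to this set form a closed affine space. Any limit point vanishes on $\{c=\infty\}$ and gives the required competitor.

Consequently $a_n$, $\sigma_n$ and the law of $\hat F$ converge as $k\to\infty$. The numerical conclusions of Proposition 5.3 and Lemmas 5.4 and 5.5 pass to the limit. So do two further facts: that $F/N\in[1/C,C]$ w.o.p., and that $\|\hat F-\mathbb E\hat F\|_{L^4}\le C\sqrt N$, by (2.2).

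Summing Lemma 5.4 over dyadic scales shows that $a_n$ and $\sigma_n$ converge, with the same limits in both geometries. Summing Lemma 5.5 gives the estimates in (ii). Since $F=\hat F$ w.o.p., the first bound in (i) follows from Proposition 5.3.

Let $W,W'$ be the two variables in (i), and let $b=\sigma_n/(a_n\sqrt N)$. Then $1+bW'=1/(1+bW)$. For $|t|\le1/(2b)$, the event $\{W'\le t\}$ equals $\{W\ge-t/(1+bt)\}$, and $|\Phi(t/(1+bt))-\Phi(t)|\le Cb$. Monotonicity treats the other $t$. This proves (i), and the last assertion of (ii) follows.

For (iii), we may assume $s\le1$. The resistance $\mathcal R_n$ is at most the resistance of each line in direction $1$, and these are independent. For fixed $k>4/s$ and large $n$, we get $\mathbb P(\mathcal R_n>t)\le(Cnt^{-s})^k$. Hence $\mathbb E\mathcal R_n^4\le n^C$, and the event $F/N\notin[1/C,C]$ is negligible in $L^2$. Taylor's formula and the $L^4$ bound give
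$$\Big\|\sqrt N\Big(n^{d-2}\mathcal R_n-\frac1{a_n}\Big)+\frac{\hat F-\mathbb E\hat F}{a_n^2\sqrt N}\Big\|_{L^2}\le CN^{-1/2}.$$
So $W'$ has mean $O(N^{-1/2})$ and standard deviation $1+O(N^{-1/2})$. This proves the assertions about $\mathcal R_n$.

Similarly, $\mathcal C_n$ is at most the total conductance of each of $n$ disjoint cuts. If $\mathbb E[c_e^s]<\infty$, then $\mathbb EF^4\le n^C$, and $\|F-\hat F\|_{L^2}$ decays faster than any power of $n$. This gives the last assertion. ∎

### 5.5. Proof of Theorem 5.2

Here $\hat F=F$. We first show that the third cumulant $\mathsf k_3(F)$ has order $N$. Let $L=\sum_j\xi_jB_j$ and
$$f=\varepsilon^{-1/20}(F/\varepsilon-L).$$
We claim that $f$ is controlled by weights with $\mathbb ES\le C$, uniformly in $\varepsilon\le1$.

We have $\kappa_j\in[1/3,4d]$, $v_j\le C$ and $|\tau_j|\le\varepsilon$. Since $\psi_j=v_jP(\mathbf 1_j/c_j)$, the matrix $K$ has operator norm at most $C$. By (2.3)–(2.5) and Schur's test, the second differences of $f$ satisfy the bound of Definition 4.1 with weights $C(1+g_j^2)$.

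By (2.3),
$$|\Delta_j(F/\varepsilon-L)|\le\beta_j:=|g_j^2-\xi_j|+\varepsilon g_j^2.$$
Since $\xi$ is orthogonal to $V$ in the unweighted product, $\|g-\xi\|_2\le C\varepsilon\sqrt N$. Thus $\sum\beta_j\le C\varepsilon N$. All moments of $g_j$ are bounded uniformly in $\varepsilon$, by (5.1) with $\lambda=1$ and $M=2$. Cauchy–Schwarz gives
$$\mathbb E\sum\beta_j^{10}\le\Big(\mathbb E\sum\beta_j\Big)^{1/2}\Big(\mathbb E\sum\beta_j^{19}\Big)^{1/2}\le C\varepsilon^{1/2}N.$$
The weights $C(1+g_j^2)+\varepsilon^{-1/20}\beta_j$ prove the claim.

Lemma 4.2 with $\phi(w)=w^2$ now gives $|\mathsf k_3(L+tf)|\le CN$ for $|t|\le1$. This cumulant is a cubic polynomial in $t$, so its coefficients are $O(N)$. Therefore
$$\mathsf k_3(F/\varepsilon)=\mathsf k_3(L)+O(\varepsilon^{1/20}N).$$
As $\mathsf k_3(L)\ge2N/27$, we can fix $\varepsilon$ so that $W=(F-\mathbb EF)/\sqrt{\operatorname{Var}F}$ satisfies $\mathbb EW^3\ge N^{-1/2}/C$.

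Let $D=d_K((W-m)/s)$. We may assume that $D\le N^{-1/2}$. Then $|m|+|s-1|\le CN^{-1/2}$, by Proposition 5.3. Let $\chi$ be a smooth compactly supported function equal to $1$ on $[-1,1]$. For $A\ge1$, put
$$\phi_1(w)=(w^2-1)\chi(w/A),\qquad\phi_2(w)=w^2-1-\phi_1(w),\qquad h_i(w)=w\phi_i(w)-\phi_i'(w).$$
Then $h_1+h_2=w^3-3w$. Since $|\phi_2''(w)|\le C|w|/A$, Lemma 4.2 gives $|\mathbb Eh_2(W)|\le CA^{-1}N^{-1/2}$.

The function $h_1$ has bounded variation, so $|\mathbb Eh_1(W)-\mathbb Eh_1(m+sZ)|\le C_AD$ for a standard Gaussian $Z$. Moreover $\mathbb Eh_1(Z)=0$, while $\mathbb Eh_1'(Z)$ and $\mathbb E[Zh_1'(Z)]$ tend to $0$ as $A\to\infty$. A Taylor expansion in $(m,s)$ yields
$$N^{-1/2}/C\le\mathbb EW^3\le C_AD+\epsilon_AN^{-1/2}+C_AN^{-1},$$
where $\epsilon_A\to0$ as $A\to\infty$. Choose $A$ large, and then $n$ large. ∎

## 6. Perspectives

Our method says nothing when one of the inequalities in (1.1) becomes an equality. Lemma 2.3 is then unavailable, and there is no reason to expect Gaussian fluctuations.

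On the cube, Lemma 5.4 gives only a small algebraic rate for $a_n\to a$. One expects a boundary correction of order $1/n$, which would rule out centring at $a$. Its expansion remains to be determined.

Finally, we handled the cube by reflection. The question raised in [R] for general domains would require estimates near the points where an electrode meets the insulating boundary.

## References

[AN] S. Andres and S. Neukamm. Berry–Esseen theorem and quantitative homogenization for the random conductance model with degenerate conductances. arXiv:1706.09493.

[AD] S. Armstrong and P. Dario. Elliptic regularity and quantitative homogenization on percolation clusters. *Comm. Pure Appl. Math.* 71 (2018).

[AS] S. Armstrong and C. Smart. Quantitative stochastic homogenization of convex integral functionals. *Ann. Sci. Éc. Norm. Supér.* 49 (2016).

[BSW] M. Biskup, M. Salvi and T. Wolff. A central limit theorem for the effective conductance: linear boundary data and small ellipticity contrasts. arXiv:1210.2371.

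[B] E. Bolthausen. An estimate of the remainder in a combinatorial central limit theorem. *Z. Wahrsch. Verw. Gebiete* 66 (1984).

[BBLM] S. Boucheron, O. Bousquet, G. Lugosi and P. Massart. Moment inequalities for functions of independent random variables. *Ann. Probab.* 33 (2005).

[C1] S. Chatterjee. A new method of normal approximation. *Ann. Probab.* 36 (2008).

[C2] S. Chatterjee. Fluctuations of eigenvalues and second order Poincaré inequalities. arXiv:0705.1224.

[CGS] L. H. Y. Chen, L. Goldstein and Q.-M. Shao. *Normal Approximation by Stein's Method*. Springer, 2011.

[CJOX] N. Clozeau, M. Josien, F. Otto and Q. Xu. Bias in the representative volume element method: periodize the ensemble instead of its realizations. arXiv:2205.14214.

[D] P. Dario. Optimal corrector estimates on percolation clusters. arXiv:1805.00902.

[DGO] M. Duerinckx, A. Gloria and F. Otto. The structure of fluctuations in stochastic homogenization. arXiv:1602.01717.

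[GNO] A. Gloria, S. Neukamm and F. Otto. Quantification of ergodicity in stochastic homogenization: optimal bounds via spectral gap on Glauber dynamics. *Invent. Math.* 199 (2015).

[GN] A. Gloria and J. Nolen. A quantitative central limit theorem for the effective conductance on the discrete torus. arXiv:1410.5734.

[GO] A. Gloria and F. Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. *Ann. Probab.* 39 (2011).

[GQ] A. Gloria and S. Qi. Moment bounds on correctors for the degenerate random conductance model. arXiv:2605.20115.

[G] G. Grimmett. *Percolation*, 2nd ed. Springer, 1999.

[N] J. Nolen. Normal approximation for a random elliptic equation. *Probab. Theory Related Fields* 159 (2014).

[NP] I. Nourdin and G. Peccati. The optimal fourth moment theorem. *Proc. Amer. Math. Soc.* 143 (2015).

[PP] M. Penrose and A. Pisztora. Large deviations for discrete and continuous percolation. *Adv. in Appl. Probab.* 28 (1996).

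[R] R. Rossignol. Noise-stability and central limit theorems for effective resistance of random electric networks. *Ann. Probab.* 44 (2016), 1053–1106.
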